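\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Proof}{\medskip P{\footnotesize ROOF}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Unilateral Small Deviations\\ of Arbitrary Gaussian Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\footnotesize {\bf Abstract.}
Let $p$ be the probability that a centered Gaussian process stays below zero.
We prove that $-\log p$ equals, up to absolute constant factors, an integral
of squared local Gaussian widths of the cone generated by the process. Nothing
is assumed about the covariance or the geometry of the parameter set. The
formula is asymptotically exact when $-\log p$ is large compared with the
statistical dimension of the cone, and it extends to nonnegative boundaries.
For nonnegative correlations we obtain $\delta/2\le-\log p\le6\delta$, where
$\delta$ is the mean of the least Cameron--Martin energy of a majorant of the
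trajectory. As applications we prove a comparison theorem, and find the decay
exponent of the $d$-parameter fractional Brownian sheet up to an absolute
factor, for all $d$ and $H$ at once.

\medskip
\noindent{\it AMS Subject Classification}. Primary 60G15; secondary 60G22, 52A23.

\smallskip
\noindent{\it Key words and phrases:} small deviations, persistence, majorizing
measures, convex cones, fractional Brownian sheet.

\smallskip
\noindent{\bf Abbreviated Title.} The Order of Unilateral Small Deviations.\par}

\section{Introduction}

For a centered Gaussian process $x(s)$, $s\in S$, and a boundary $f\ge0$, put
\begin{equation}\label{L}
L(x,f)=-\log P\{x(s)\le f(s),\ s\in S\},\qquad L(x)=L(x,0).
\end{equation}
These unilateral, or persistence, probabilities occur in the study of random
polynomials, the Burgers equation and random interfaces (see \cite{AS}).
The first problem about (\ref{L}) is to find its order of magnitude. Molchan
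\cite{M08} considers the next one, the existence of decay exponents, and
shows how a positive level can be replaced by zero for self-similar processes.

The order of (\ref{L}) has been known for particular classes of processes.
Li and Shao \cite{LS} gave general upper and lower estimates. These agree for
the fractional Brownian sheet, sharpening \cite{CKS}, but need not agree in
general. Stationary processes have been treated under conditions on the
covariance \cite{DM} or on the spectral measure \cite{FFN,FFM}. Two neighboring
problems, by contrast, have general geometric solutions. The size of
$E\sup x$ is given by Talagrand's majorizing measure theorem \cite{T87}.
Bilateral small deviations were linked to metric entropy by Kuelbs and Li
\cite{KL}, and Mourtada \cite{Mo} has recently characterized them by entropy
and local widths. The bilateral theory concerns symmetric convex sets, whereas
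the event $\{x\le0\}$ is a cone.

In this paper we find the order of $L(x)$ for every Gaussian process. For a
nonnegative measure $\mu$ with finite support in $S$ write
$x(\mu)=\int x\,d\mu$ and $\sigma^2(\mu)=Ex(\mu)^2$. Theorem~1 says that
\begin{equation}\label{main}
L(x)\asymp\inf_{\|\varphi\|_x\le1}\int_0^1
E\Big(\sup\{x(\mu):\ \sigma(\mu)\le1,\ \varphi(\mu)\le a\}\Big)^2\frac{da}{a}.
\end{equation}
Here $\|\cdot\|_x$ is the norm of the reproducing kernel Hilbert space
${\cal H}_x$. Throughout, $\asymp$ means that the ratio of the two sides lies
between absolute positive constants. The theorem also bounds the difference
of the two sides. It yields a version with a boundary $f$ (Proposition~1) and
shows that comparable covariance operators have comparable values of $L$
(Proposition~2). When the correlations are nonnegative, a single expected
supremum suffices in place of (\ref{main}) (Theorem~2).

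The last section returns to the fractional Brownian sheet. Its decay exponent
was shown to exist in \cite{M08}. We determine it up to an absolute factor for
every index $H$ and any number of parameters (Theorem~3). Its exact value
remains unknown.

\section{General results}

We take $S$ countable; a continuous process is restricted to a countable dense
set. We exclude the case $x\equiv0$. Call $\mu$ {\it admissible} for
$(\varphi,a)$ if $\sigma(\mu)\le1$ and $\varphi(\mu)\le a$. For
$\|\varphi\|_x\le1$ and $0<a\le1$ define
\[
w_\varphi^2(a)=E\Big(\sup_{\mu\ {\rm admissible}}x(\mu)\Big)^2,\qquad
I(x)=\inf_{\|\varphi\|_x\le1}\int_0^1w^2_\varphi(a)\,\frac{da}a .
\]
The supremum is nonnegative because $\mu=0$ is admissible. Since
$\varphi(\mu)\le\sigma(\mu)$, the number
\[
\delta(x)=w^2_\varphi(1)=E\big(\sup\{x(\mu):\sigma(\mu)\le1\}\big)^2\ge1/2
\]
does not depend on $\varphi$. It is the statistical dimension \cite{ALMT} of
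the cone generated by the variables $x(s)$.

\medskip
{\bf Theorem~1.} For every centered Gaussian process the quantities
$L=L(x)$, $I=I(x)$, $\delta=\delta(x)$ satisfy
\begin{equation}\label{th1}
I/63\le L\le173\,I,\qquad \delta/2\le\min(L,I).
\end{equation}
If $I<\infty$, then also
\begin{equation}\label{th1b}
|L-I|\le\delta\,\big(85+2\log(1+I/\delta)\big).
\end{equation}

{\it Remarks.} 1. Let $F\ni0$ be a set of centered jointly Gaussian variables.
Then ${\rm Var}\sup F\le\sup_{\eta\in F}E\eta^2\le2\pi(E\sup F)^2$. Hence the
majorizing measure theorem \cite{T87} gives
\[
w_\varphi(a)\asymp\inf_{(F_k)}\,\sup_{\eta\in F}\,
\sum_{k\ge0}2^{k/2}\,{\rm dist}_{L^2}(\eta,F_k),
\qquad F=\{x(\mu):\mu\ \mbox{admissible}\},
\]
where $F_k\subset F$, $|F_0|=1$, $|F_k|\le2^{2^k}$. So the order of $L$ is
expressed through the Hilbert geometry of the cone alone.

2. By (\ref{th1}) and (\ref{th1b}), $L/I\to1$ along any sequence of processes
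with $L/\delta\to\infty$. This regime does occur. If $x(j)=\zeta_j-\zeta_{j+1}$,
$1\le j<n$, with independent standard $\zeta_j$, then $L=\log n!$ and
$\delta\le n$.

3. The proof writes $L$ as an integral of Fisher information and uses the fact
that the score takes values in the cone. Bounding Fisher information by the
Gaussian width of a set of gradients is an idea of Eldan \cite{El}. Integrals
along a Gaussian channel also appear in Zadik's proof \cite{Za} of the
majorizing measure theorem. The inequality $\delta\le2L$ is a standard
consequence of (\ref{T2}) below; compare \cite{CJ}.

\medskip
We use the following known facts. Let $z$ have the standard Gaussian law
$\gamma$ in $R^n$. Talagrand's transport inequality \cite{T96} implies that
for every closed set $K$
\begin{equation}\label{T2}
E\,{\rm dist}^2(z,K)\le-2\log\gamma(K).
\end{equation}
If $M$ is a finite supremum of centered Gaussian variables of variance at
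most $1$, then $P\{M>EM+b\}\le e^{-b^2/2}$ (see \cite{Li}). Consequently
\begin{equation}\label{conc}
E(M-EM-b)_+^2\le2e^{-b^2/2},\qquad b\ge0.
\end{equation}
Finally, let $P_tF(y)=EF(e^{-t}y+\sqrt{1-e^{-2t}}\,z)$, where $F$ is a bounded
probability density with respect to $\gamma$, and let
$J(t)=\int|\nabla\log P_tF|^2P_tF\,d\gamma$. Then (see \cite[Ch.~5]{BGL})
\begin{equation}\label{deB}
\int F\log F\,d\gamma=\int_0^\infty J(t)\,dt,\qquad
e^{2t}J(t)\ \mbox{is nonincreasing}.
\end{equation}

\Proof. {\it Reduction to finite $S$.} Let finite sets $S_j$ increase to $S$.
The corresponding quantities satisfy $L_j\uparrow L$, $\delta_j\uparrow\delta$
and $I_j\le I_{j+1}\le I$. Choose $\varphi_j$ in the unit ball of ${\cal H}_x$
that attains $I_j$ within $1/j$. Along a subsequence, $\varphi_j$ converges
weakly, and so pointwise, to some $\varphi$ in this ball. If $\mu$ is
admissible for $(\varphi,a)$ and $0<c<1$, then for large $j$ the measure $c\mu$
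is supported in $S_j$ and is admissible for $(\varphi_j,a)$. Fatou's lemma
gives $I\le\lim I_j$. It is therefore enough to consider finite $S$.

Write $x(s)=\ip z{e_s}$, where the vectors $e_s$ span $R^n$. We identify
${\cal H}_x$ with $R^n$ by $\varphi(s)=\ip\varphi{e_s}$. Let $C$ be the convex
cone generated by the $e_s$, let $\Pi$ be the metric projection on $C$, and put
\[
D=\{y:\ip ye\ge0\ \mbox{for all}\ e\in C\}.
\]
Then $L=-\log\gamma(D)$ and $w_\varphi^2(a)=EM_a^2$, where
\[
M_a=\max\{\ip ze:\ e\in C,\ |e|\le1,\ \ip\varphi e\le a\}.
\]
Since $M_1=|\Pi z|={\rm dist}(z,-D)$, inequality (\ref{T2}) gives
$\delta\le2L$. Since $M_a\ge aM_1$, we have $\delta\le2I$.

If $\ip\varphi e\le0$ for some unit vector $e\in C$, then $w_\varphi^2\ge1/2$
on $(0,1]$ and the integral of $w_\varphi^2(a)/a$ diverges. So only
$\varphi\in D$ matter in the definition of $I$. If $\gamma(D)=0$, then $D$ lies
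in a hyperplane, $C$ contains a line, and $I=L=\infty$. From now on
$\gamma(D)>0$.

Let $X$ be independent of $z$, with density $F={\bf 1}_D/\gamma(D)$ relative
to $\gamma$, and let $m=EX$. Note that $m\ne0$, because $\ip me>0$ for nonzero
$e\in C$. For $\tau>0$ set $\alpha=(1+\tau^2)^{-1/2}$, $\beta=\tau\alpha$, and
\[
G=\alpha X-\beta z,\quad G'=\beta X+\alpha z,\quad
v=\alpha E(G'\,|\,G),\quad \kappa(\tau)=E|v|^2 .
\]

{\bf Lemma~1.} The following relations hold:

(a) $v\in C$, \ $Ev=\alpha\beta m$, \ $E\ip vz=\kappa(\tau)$;

(b) $L=\int_0^\infty\kappa(\tau)\,d\tau/\tau$;

(c) $\kappa\le\delta$, \ $|m|\le2\sqrt\delta$, \
$|Ev|\le2\tau\sqrt\delta$, \ $\int_1^\infty\kappa(\tau)\,d\tau/\tau\le\delta$;

(d) $m/\tau+(1+\tau^2)E(v\,|\,z)-z\in D$.

\Proof\ {\footnotesize OF} L{\footnotesize EMMA}~1.
The pair $(G,G')$ is a rotation of $(X,z)$:
\[
X=\alpha G+\beta G',\qquad z=\alpha G'-\beta G .
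\]
It has the density $F(\alpha y+\beta y')$ relative to $\gamma\otimes\gamma$.
With $e^{-t}=\alpha$, the density of $G$ relative to $\gamma$ is thus $P_tF$.
From $\nabla P_tF(y)=(\alpha/\beta)E\,zF(\alpha y+\beta z)$ we get
\begin{equation}\label{score}
v=\beta\,\nabla\log P_tF(G).
\end{equation}
As $D+D\subset D$, the function $P_tF$ is nondecreasing in every direction
from $D$. Hence $v$ belongs to the dual cone of $D$, which is $C$. The formula
for $Ev$ is immediate. Since $D$ is a cone, $|X|$ and $|z|$ have the same law.
Therefore
\[
E\ip vG=\alpha E\ip{G'}G=\alpha^2\beta\,(E|X|^2-E|z|^2)=0 .
\]
Together with $E(z\,|\,G)=v-\beta G$, this completes (a).

By (\ref{score}), $\kappa=\beta^2J(t)$. Also $d\tau/\tau=dt/\beta^2$ and
$\int F\log F\,d\gamma=L$. So (b) follows from (\ref{deB}).

By (a), $\kappa\le E|v|M_1\le\sqrt{\kappa\delta}$, that is, $\kappa\le\delta$.
At $\tau=1$ we obtain $|m|/2=|Ev|\le\sqrt\delta$. The bound on $|Ev|$ for any
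$\tau$ follows from $\alpha\beta\le\tau$. By (\ref{deB}), the function
$\kappa/(\alpha\beta)^2$ is nonincreasing, and so it is at most $4\delta$ for
$\tau\ge1$. This gives the last part of (c), because
$\int_1^\infty4\tau(1+\tau^2)^{-2}d\tau=1$.

By convexity, $D$ contains $E(X\,|\,G)=\alpha G+\tau v$. It then also contains
the conditional mean of this vector given $z$, which equals
$\alpha^2m-\alpha\beta z+\tau E(v\,|\,z)$. Division by $\alpha\beta$ gives (d).
$\diamond$

\medskip
We now show that $\kappa$ and $w^2_\varphi$ bound each other after a small
change of argument. Put $g(u)=u+2\log(1+u)$, $u\ge0$. If $0\le k(u)\le\delta$
and $\int_0^\infty k\,du\le A$, then
\begin{equation}\label{bath}
\int_0^\infty k(u)g'(u)\,du\le A+2\delta\log(1+A/\delta).
\end{equation}
Indeed, $g'$ is decreasing, so the extremal $k$ is
$\delta\,{\bf 1}_{[0,A/\delta]}$.

{\it Upper bound for $I$.} Take $\varphi=m/|m|$. Pairing (d) with the vectors
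$e$ in the definition of $M_a$, we find
\[
M_a\le|m|a/\tau+(1+\tau^2)\,|E(v\,|\,z)| .
\]
Choose $\tau=e^{-u}$ and $a=e^{-g(u)}$. Then $\tau^2\le a/\tau=(1+u)^{-2}$,
and (c) gives $w_\varphi(a)\le\sqrt{\kappa(\tau)}+3\sqrt\delta\,(1+u)^{-2}$.
Thus
\[
w_\varphi^2(e^{-g(u)})\le\kappa(e^{-u})+15\,\delta\,(1+u)^{-2}.
\]
Integrate against $g'(u)\,du$. By (b) and (\ref{bath}),
\begin{equation}\label{IL}
I\le L+2\delta\log(1+L/\delta)+30\,\delta .
\end{equation}

{\it Upper bound for $L$.} Take any $\varphi\in D$ with $|\varphi|\le1$, and
put $\eta=\ip\varphi v\ge0$. Since $v\in C$, we have
$\ip vz\le(|v|+\eta/a)M_a$. By (a),
\[
\kappa\le\sqrt\kappa\,w_\varphi(a)+a^{-1}E\eta M_1,
\quad\mbox{whence}\quad
\kappa\le w^2_\varphi(a)+2a^{-1}E\eta M_1 .
\]
This time choose $a=e^{-u}$ and $\tau=e^{-g}$, where $g=g(u)$. By (c),
$E\eta\le2\tau\sqrt\delta$ and $E\eta^2\le\delta$. Furthermore,
\[
M_1\le\sqrt\delta+2\sqrt g+(M_1-EM_1-2\sqrt g)_+ .
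\]
Using (\ref{conc}) and $\delta\ge1/2$, we get
\[
E\eta M_1\le2\tau\sqrt\delta\,(\sqrt\delta+2\sqrt g)+\tau\sqrt{2\delta}
\le\tau\delta\,(4+4\sqrt{2g})\le7\tau\delta\sqrt{1+g}.
\]
Since $\tau/a=(1+u)^{-2}$ and $1+g\le3(1+u)$, it follows that
\[
\kappa(e^{-g(u)})\le w_\varphi^2(e^{-u})+25\,\delta\,(1+u)^{-3/2}.
\]
Integrate against $g'(u)\,du$; the last term contributes $250\delta/3$. The
range $\tau\ge1$ adds at most $\delta$ to the integral in (b). Applying
(\ref{bath}) and taking the infimum over $\varphi$, we arrive at
\begin{equation}\label{LI}
L\le I+2\delta\log(1+I/\delta)+85\,\delta .
\end{equation}

Now (\ref{th1}) follows from (\ref{IL}), (\ref{LI}), $\log(1+u)\le u$ and
$\delta\le2\min(L,I)$. For (\ref{th1b}), use (\ref{LI}) when $L\ge I$ and
(\ref{IL}) when $L<I$. $\diamond$

\medskip
A boundary is handled by adding one independent standard Gaussian variable
$\zeta$ to the process. For $f\ge0$ define
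\[
N(f)=\inf\{N\ge1:\ I(x-\zeta f/\sqrt N)\le252\,N\},\qquad\inf\emptyset=\infty .
\]

{\bf Proposition~1.} There is an absolute constant $A$ such that for every
centered Gaussian process and every $f\ge0$
\[
N(f)\le\max(1,L(x,f))\le A\,N(f/A).
\]

{\it Remark.} For $f\equiv\varepsilon$ this describes
$-\log P\{\sup x\le\varepsilon\}$, in the range where it exceeds $1$, up to
absolute factors in its value and in $\varepsilon$. The bilateral problem,
for which see \cite{Mo}, is the special case of the family $\{\pm x(s)\}$.

\Proof. Write $y_N=x-\zeta f/\sqrt N$. If $N=\max(1,L(x,f))$ is finite, then
\[
P\{y_N\le0\}\ge P\{x\le f\}\,P\{\zeta\ge\sqrt N\}\ge e^{-N}e^{-N-2}\ge e^{-4N}.
\]
By Theorem~1, $I(y_N)\le252N$, which is the first inequality. Conversely,
\begin{equation}\label{lift}
P\{y_N\le0\}\le P\{x\le bf\}+\tfrac12e^{-b^2N/2},\qquad b>0 .
\end{equation}
If $I(y_N)\le252N$, the left side is at least $e^{-44000N}$ by Theorem~1.
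Taking $b=300$, we obtain $L(x,300f)\le44000N+\log2$. So $A=45000$ will do.
$\diamond$

\medskip
Slepian's lemma compares two processes with equal variances and ordered
covariances. Theorem~1 gives a comparison in which constant factors are
allowed.

\medskip
{\bf Proposition~2.} Let $x$ and $y$ be centered Gaussian processes on $S$.
Suppose that, for measures with finite support,
\[
Ey(\nu)^2\le A\,Ex(\nu)^2\ \ \mbox{for all signed }\nu,\qquad
Ex(\mu)^2\le B\,Ey(\mu)^2\ \ \mbox{for all }\mu\ge0 .
\]
Then $L(y)\le11000\,AB\,L(x)$.

{\it Remark.} The second condition holds if $Ex(s)x(t)\le B\,Ey(s)y(t)$ for
all $s,t$. The proposition implies that a linear map with condition number $k$
changes the logarithm of the normalized solid angle of a convex cone by a
factor of at most $11000k^2$, in any dimension. For the statistical dimension
a bound of this kind is given in \cite{ALW}.

\Proof. We may take $S$ finite. Let $\|\varphi\|_x\le1$. For each probability
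measure $\mu$,
\[
\varphi(\mu)\le(Ex(\mu)^2)^{1/2}\le\sqrt B\max_{\|\psi\|_y\le1}\psi(\mu).
\]
By the minimax theorem there is a single $\psi$ with $\|\psi\|_y\le1$ and
$\varphi\le\sqrt B\,\psi$ on $S$. If $\mu$ is admissible for $y$ and
$(\psi,a)$, then $\mu/\sqrt B$ is admissible for $x$ and $(\varphi,a)$.
By the first condition, $\sqrt A\,x$ has the law of $y$ plus an independent
centered Gaussian process. Jensen's inequality now gives
$w_\psi^2(a)\le AB\,w_\varphi^2(a)$, the left side being computed for $y$.
Hence $I(y)\le AB\,I(x)$, and Theorem~1 applies. $\diamond$

\section{Nonnegative correlations}

Consider the least energy needed to raise the boundary above a given
trajectory, and its mean:
\[
V(f)=\min\{\|\varphi\|_x^2:\ x\le f+\varphi\ \mbox{on}\ S\},\qquad
\delta(x,f)=EV(f),
\]
where $\min\emptyset=\infty$. By weak compactness, $V(f)$ is the increasing
limit of the same minima for finite sets $S_j\uparrow S$. For finite $S$ it is
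the squared distance from $z$ to the polyhedron $\{x\le f\}$. In particular,
$\delta(x,0)=\delta(x)$.

\medskip
{\bf Theorem~2.} If $Ex(s)x(t)\ge0$ for all $s,t\in S$, then
\begin{equation}\label{th2}
\delta(x)/2\le L(x)\le6\,\delta(x).
\end{equation}
Moreover, for every $f\ge0$,
\begin{equation}\label{th2b}
\delta(x,f)/2\le L(x,f)\le13\,\big(1+\delta(x,f/5)\big).
\end{equation}

{\it Remarks.} 1. When $\delta$ is finite, ${\rm Var}\sqrt{V(0)}\le1$. So a
single typical trajectory of the unconditioned process reveals the order of
$L$, however rare the event $\{x\le0\}$ may be.

2. The sign condition cannot be omitted, by Remark~2 to Theorem~1. Independent
variables show that $6$ cannot be replaced by a number below $\log4$.

3. In geometric terms, (\ref{th2}) bounds from below the solid angle of a cone
containing its dual. Bounds exponential in the ambient dimension appear in
\cite{HPS}. Here only the statistical dimension of the dual cone enters.

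\Proof. We may take $S$ finite, and we keep the notation of Section~2. Both
lower bounds follow from (\ref{T2}). The hypothesis means that $C\subset D$.
In particular, $C$ contains no line, so $\gamma(D)>0$ and Lemma~1 applies.
We have to show that $\kappa(\tau)$ is small for small $\tau$.

Put $Y(z)=\Pi z+\Pi(-z)$. This function is even, and $E|Y|^2\le4\delta$. Also
\[
Y(z)-z\in D,
\]
because $\Pi z-z\in D$ and $\Pi(-z)\in C\subset D$. For $0<\rho\le1$ let
\[
Y_\rho(z)=\int Y(\rho z+\sqrt{1-\rho^2}\,y)\,\gamma(dy).
\]
By convexity, $Y_\rho(z)-\rho z\in D$. Since $Y$ is even, its Hermite expansion
has no terms of degree one. Therefore
\[
E|Y_\rho-EY|^2\le\rho^4E|Y-EY|^2 .
\]
Lemma~1(a) and the Cauchy--Schwarz inequality give
\begin{align*}
\rho\kappa=E\ip v{\rho z}\le E\ip v{Y_\rho}
&\le|Ev|\,|EY|+\rho^2\sqrt\kappa\,(E|Y-EY|^2)^{1/2}\\
&\le2\sqrt\delta\,(|Ev|^2+\rho^4\kappa)^{1/2}.
\end{align*}
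Take $\rho^2=|Ev|/\sqrt\kappa\in(0,1]$. Then
$\kappa^{3/2}\le8\delta|Ev|\le16\tau\delta^{3/2}$ by Lemma~1(c), so that
\[
\kappa(\tau)\le\delta\min\{1,(16\tau)^{2/3}\}.
\]
Splitting the integral in Lemma~1(b) at $1/16$ and at $1$, we conclude that
$L\le\delta\,(3/2+\log16+1)<6\delta$.

For (\ref{th2b}), put $N=1+\delta(x,f)$. The process $y_N=x-\zeta f/\sqrt N$
again has nonnegative correlations. If $x\le f+\varphi$, then
\[
y_N\le\varphi+(\sqrt N-\zeta)f/\sqrt N .
\]
The squared norm of the right side in ${\cal H}_{y_N}$ is at most
$\|\varphi\|_x^2+(\sqrt N-\zeta)^2$. Thus
$\delta(y_N)\le\delta(x,f)+N+1=2N$, and $L(y_N)\le12N$ by (\ref{th2}). Now
(\ref{lift}) with $b=5$ gives $L(x,5f)\le12N+\log2\le13N$. $\diamond$

\section{Fractional Brownian sheet}

Let $x(s)$, $s\in[0,\infty)^d$, be the fractional Brownian sheet of index
$0<H<1$. Its covariance is the product of $d$ covariances of fractional
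Brownian motion. The field
$\xi(t)=e^{-H(t_1+\dots+t_d)}x(e^{t_1},\dots,e^{t_d})$ is stationary, with
covariance
\[
K(t)=\prod_{i=1}^dr(t_i),\qquad r(u)=\cosh Hu-\tfrac12|2\sinh(u/2)|^{2H}>0 .
\]
By Slepian's lemma (see \cite[Proposition~1]{M08}) the limit
\[
\Theta_d(H)=-\lim_{T\to\infty}T^{-d}\log P\{\xi(t)\le0,\ t\in[0,T]^d\}
\]
exists. The substitution $q=e^{-|u|}$ and an integration by parts give
\[
R_H:=\int_{-\infty}^\infty r(u)\,du=\frac{2\,\Gamma(1-H)\Gamma(2H)}{\Gamma(1+H)} .
\]

{\bf Theorem~3.} With absolute constants, for all $d\ge1$ and $0<H<1$,
\[
\Theta_d(H)\asymp\frac{d\log2d}{H\,R_H^{\,d}} .
\]

{\it Remark.} For $d=1$ this agrees with the exact value $1-H$ found in
\cite{M99}. For the Brownian sheet we get $\Theta_d(1/2)\asymp4^{-d}d\log2d$.
By \cite[Theorem~2]{M08}, the exponent
\[
\theta_0(H)=-\lim_{T\to\infty}(\log T)^{-2}\log P\{x(s)<1,\ s\in[0,T]^2\}
\]
lies between $\Theta_2(H)$ and $4\Theta_2(H)$. Hence
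$\theta_0(H)\asymp H(1-H)^2$.

\Proof. Put $Q=[0,T]^d$ and
\[
h=\min(H,1-H),\qquad\lambda(u)=\log_+\frac1{h|u|},\qquad b=\frac{d\log2d}{8H}.
\]
Let $\delta_T$ be the value of $\delta$ for $\xi$ on $Q$. By Theorem~2, it
suffices to prove that $\delta_T\asymp bT^dR_H^{-d}$ for large $T$. The
elementary properties of $r$ that we need are collected in Lemma~2 below.
The constants $c_i>0$ are absolute.

{\it Upper bound.} We construct a majorant of $\xi$. Cover $Q$ by at most
$(hT+1)^d$ cubes $Q_j=(j+[0,1]^d)/h$, $j\in Z^d$. We have
\[
E|\xi(t)-\xi(t')|^2\le2\sum_i(1-r(t_i-t_i')).
\]
By Lemma~2(b), the $\varepsilon$-entropy of $Q_j$ in the $L^2$ metric is at
most $c_1(d/H)\log(4d/\varepsilon)$ for $\varepsilon\le\sqrt2$. Dudley's entropy
bound \cite{Li} shows that
\[
a:=E\sup_{Q_j}\xi+4\sqrt d\le c_2\sqrt b .
\]
By (\ref{conc}), the variables $U_j=(\sup_{Q_j}\xi-a)_+$ satisfy
$EU_j^2\le2e^{-8d}$. Choose $l=l(d,H)$ so that
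$(\int_{-l}^lr)^d\ge R_H^d/2$, and set
\[
\varphi_0(t)=2aR_H^{-d}\int_{[-l,T+l]^d}K(t-t')\,dt',\qquad
\varphi_1(t)=(2e)^d\sum_jU_jK(t-j/h).
\]
Then $\varphi_0\ge a$ on $Q$, and $\varphi_1\ge U_j$ on $Q_j$ by Lemma~2(a).
So $\xi\le\varphi_0+\varphi_1$ on $Q$. Lemma~2(a) also gives
$\sum_{k\in Z}r(k/h)\le3$. Consequently
\[
\|\varphi_0\|_\xi^2\le4a^2R_H^{-d}(T+2l)^d,\qquad
E\|\varphi_1\|_\xi^2\le2\,(12e^{-6})^d(hT+1)^d .
\]
Since $h\le3/R_H$ and $36e^{-6}<1$, we obtain
$\limsup\delta_T/T^d\le c_3bR_H^{-d}$.

{\it Lower bound.} Let $\mu$ be a random finite measure on $Q$. Every majorant
$\varphi$ of $\xi$ satisfies
\[
\int\xi\,d\mu\le\int\varphi\,d\mu\le\|\varphi\|_\xi
\Big(\iint K(t-t')\,\mu(dt)\mu(dt')\Big)^{1/2}.
\]
Therefore
\begin{equation}\label{dual}
E\int\xi\,d\mu\le\Big(\delta_T\,E\iint K(t-t')\,\mu(dt)\mu(dt')\Big)^{1/2}.
\end{equation}
Take $r=r_1+r_2$ from Lemma~2(d), and put $K_1(t)=K(t)-\prod_ir_2(t_i)$. This
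is a sum of products of covariance functions. Hence we can write
$\xi=\xi_1+\xi_2$ with independent continuous terms, where $\xi_1$ has
covariance $K_1$. Moreover,
\begin{equation}\label{K1}
K_1(0)\ge\tfrac12,\qquad K_1\le1,\qquad
K_1(t)\le\sum_ir_1(t_i)\prod_{j\ne i}r(t_j).
\end{equation}
Apply (\ref{dual}) to $\mu(dt)=\exp(k\xi_1(t)-k^2K_1(0)/2)\,dt$, where
$k=\sqrt{c_4b}$ and $c_4\le1/4$ will be chosen later. The left side equals
$kK_1(0)T^d$. The expectation on the right is at most $T^d\int Ke^{k^2K_1}dt$.
Thus
\begin{equation}\label{low}
\delta_T\ge\frac{k^2T^d}{4R_H^d\;Ee^{k^2K_1(\omega)}},
\end{equation}
where $\omega=(\omega_1,\dots,\omega_d)$ has independent coordinates with
density $r/R_H$. It remains to bound the last expectation by an absolute
constant.

Let $\Lambda=\sum_i\lambda(\omega_i)$. Since $r/R_H\le h$,
\[
Ee^{\lambda(\omega_1)/2}\le1+2\int_0^1(u^{-1/2}-1)\,du=3 .
\]
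Hence $P\{\Lambda>b\}\le3^de^{-b/2}$ and $Ee^{\Lambda/(2d)}\le3$. On the event
$\Lambda\le b$, Jensen's inequality gives
\[
\sum_ie^{-4H\lambda(\omega_i)}\ge de^{-4Hb/d}=\sqrt{d/2}.
\]
On this event (\ref{K1}) and Lemma~2(c),(d) yield
\[
k^2K_1(\omega)\le c_4b\cdot2H(d+\Lambda)\,e^{(1-\sqrt{d/2})/4}
\le\tfrac12(1+\Lambda/d).
\]
The last step holds for a small absolute $c_4$, because
$d^2\log(2d)\,e^{-\sqrt{d/32}}$ is bounded in $d$. We conclude that
\[
Ee^{k^2K_1(\omega)}\le3\sqrt e+3^de^{k^2-b/2}
\le3\sqrt e+3^d(2d)^{-d/32}\le c_5 .
\]
With (\ref{low}), this proves the theorem. $\diamond$

\medskip
{\bf Lemma~2.} For $u>0$ the following hold.

(a) $\frac12e^{-hu}\le r(u)\le\frac32e^{-hu}$; in particular,
$1/h\le R_H\le3/h$.

(b) $1-r(u)\le u^{2H}$ if $H<1/2$, and $1-r(u)\le2hu$ if $H\ge1/2$.

(c) $1-r(u)\ge\frac14\min(hu,1)^{4H}=\frac14e^{-4H\lambda(u)}$.

(d) $r=r_1+r_2$, where $r_1,r_2$ are nonnegative covariance functions with
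$r_2(0)\le1/2$ and $r_1(u)\le2H(1+\lambda(u))$.

\Proof. With $q=e^{-u}$ we have
\begin{equation}\label{rq}
2r(u)=q^H+q^{-H}\big(1-(1-q)^{2H}\big).
\end{equation}

{\it The case} $H<1/2$. Here $1-(1-q)^{2H}=\sum_{j\ge1}p_jq^j$ with $p_j\ge0$
and $\sum p_j=1$. So $r=r_1+r_2$, where
\[
r_1(u)=\tfrac12\sum_{j\ge1}p_je^{-(j-H)|u|},\qquad r_2(u)=\tfrac12e^{-H|u|} .
\]
Both terms are covariance functions decreasing in $|u|$, and (a) follows.
For $u\le1$, the identity
\[
2(1-r(u))=(2\sinh(u/2))^{2H}-(2\sinh(Hu/2))^2
\]
and the bounds $u\le2\sinh(u/2)\le1.05u$ give
$u^{2H}/4\le1-r(u)\le u^{2H}$. Since $r$ is positive and decreasing, this
proves (b) and (c) for all $u$. Next, $r_1(u)\le-He^{Hu}\log(1-q)$. For
$u\le1$ we have $1-q\ge u/2\ge hu$, and so $r_1(u)\le2H\lambda(u)$. For
$u\ge1$ we have $r_1(u)\le r_1(1)\le H$. This proves (d).

{\it The case} $H\ge1/2$. Part (d) holds with $r_1=r$ and $r_2=0$. Since
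$2H=2-2h$, the weighted arithmetic--geometric mean inequality gives
\[
(1-q)^2\le(1-q)^{2H}\le2h(1-q)+(1-2h)(1-q)^2 .
\]
Insert the upper bound in (\ref{rq}) and use $q^{1-h}\ge q^{1+h}$. We get
$r(u)\ge q^h(1-h(1-q))$, which implies (b) and the lower bound in (a).
Now insert the lower bound, and put $y=q^h$, so that $q\le y^2$. Then
\[
2r(u)\le2y+q(y^{-1}-y)\le3y-y^3 .
\]
This completes (a). It also gives $1-r(u)\ge(1-y)^2\ge\min(hu,1)^2/4$, and (c)
follows because $4H\ge2$. $\diamond$

\end{document}
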